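\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{\bf Observability and Null Controllability from Measurable Sets for Stochastic Parabolic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a stochastic parabolic equation with Lipschitz principal part and bounded adapted lower order and noise coefficients is observable from every space-time set of positive measure. By duality, the corresponding backward equation is null controllable from every such set. To our knowledge, all earlier stochastic results for such sets need coefficients that are constant or analytic in space. The proof combines a Carleman estimate with a Remez-type inequality for the mean square of the solution.
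\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}. 60H15, 93B05, 93B07.

\medskip
\noindent{\bf Key Words}. stochastic parabolic equations, observability, measurable sets, propagation of smallness, Carleman estimate.

\section{Introduction}

Fix $T>0$ and a bounded connected open set $G\subset\R^n$ of class $C^2$, and write $Q=(0,T)\times G$. Let $A$ be a deterministic symmetric matrix field on $Q$ such that, for some $K\ge1$,
\begin{equation}\label{A}
K^{-1}|\xi|^2\le A\xi\cdot\xi\le K|\xi|^2,\qquad |A(t,x)-A(t',x')|\le K(|t-t'|+|x-x'|).
\end{equation}
Let $W$ be a real Brownian motion on a filtered probability space $(\Omega,\cF,\F,\mathbb P)$, $\F=\{\cF_t\}_{t\ge0}$, satisfying the usual conditions. The subscript $\F$ on a function space indicates progressively measurable processes.

We are concerned with the equation
\begin{equation}\label{eq}
\begin{cases}
dy-\dv(A\nabla y)\,dt=(a_1\cdot\nabla y+a_2y)\,dt+a_3y\,dW(t)&\text{in }Q,\\
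y=0&\text{on }(0,T)\times\partial G,
\end{cases}
\end{equation}
where $a_1,a_2,a_3$ are progressively measurable random fields with
\begin{equation}\label{low}
|a_1|+|a_2|+|a_3|\le K.
\end{equation}
No continuity of these three coefficients is assumed.

\begin{definition}
A solution to \eqref{eq} is a process $y\in L^2_\F(\Omega;C([0,T];L^2(G)))\cap L^2_\F(0,T;H^1_0(G))$ that satisfies the time-integrated equation in $H^{-1}(G)$, almost surely.
\end{definition}

Every $\cF_0$-measurable $y(0)\in L^2(\Omega\times G)$ gives a unique solution; see \cite{LZ} for this and for the backward equation below. We put
$$
\rho(t,x)=\big(\E\,y(t,x)^2\big)^{1/2},\qquad \|y(t)\|=|\rho(t,\cdot)|_{L^2(G)} .
$$
It\^o's formula gives $\|y(t)\|\le e^{C(t-t')}\|y(t')\|$ for $t'\le t$, with $C=C(K)$. For $D\subset Q$ we write $D_t=\{x:(t,x)\in D\}$, and $|D|$ is Lebesgue measure. The letter $C$ denotes constants that do not depend on the solution.

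The question we address is whether $y(T)$ is controlled by the values of $y$ on an arbitrary measurable set $D$ with $|D|>0$. Its dual is the null controllability of
\begin{equation}\label{back}
\begin{cases}
dz+\dv(A\nabla z)\,dt=\big(\dv(a_1z)-a_2z-a_3Z+\mathbf 1_Du\big)dt+Z\,dW(t)&\text{in }Q,\\
z=0\ \text{ on }(0,T)\times\partial G,\qquad z(T)=z_T\ \text{ in }G.
\end{cases}
\end{equation}

For deterministic equations this question has a long history, largely because of its role in time optimal control. Phung and Wang \cite{PW} treated the product of a measurable set of times and an open set. General measurable sets were reached by Apraiz, Escauriaza, Wang and Zhang \cite{AEWZ} for the heat equation, and in \cite{EMZ} for analytic coefficients. Burq and Moyano \cite{BM} handled time-independent Lipschitz coefficients through the elliptic theorem of Logunov and Malinnikova \cite{LM}. Very recently, M.~Wang and C.~Zhang \cite{WZ} treated heat equations with bounded space-time potentials.

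Less is known in the presence of noise. When $D=(0,T)\times G_0$ with $G_0$ open, observability of \eqref{eq} follows from the global Carleman estimates of \cite{BRT,TZ}, and X.~Liu \cite{Liu} removed the assumption that $a_3$ is Lipschitz in $x$. L\"u and Yin \cite{LY} allowed a measurable set of times, for convex $G$ and still with $G_0$ open. For the companion problem, in which a forward equation is controlled, measurable sets appear in \cite{Lu,YZ} for coefficients independent of $x$, and in the recent work of Y.~Liu and Wu \cite{LW} for coefficients analytic in $x$ on a torus. We know of no observability estimate from general measurable sets for a stochastic parabolic equation with non-analytic, space-dependent coefficients.

We answer the question under \eqref{A} and \eqref{low} alone.

\begin{theorem}\label{th1}
Let $D\subset Q$ be measurable with $|D|>0$. There is $C=C(G,T,K,D)$ such that every solution to \eqref{eq} satisfies
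\begin{equation}\label{obs}
\|y(T)\|\le C\int_D\big(\E\,y(t,x)^2\big)^{1/2}dxdt .
\end{equation}
If $T\le1$ and $|D_t|\ge\gamma>0$ for a.e.\ $t\in(0,T)$, one can take $C=e^{C'/T}$ with $C'=C'(G,K,\gamma)$.
\end{theorem}

\begin{theorem}\label{th2}
Let $\F$ be the augmented natural filtration of $W$, and let $D$ and $C$ be as in Theorem \ref{th1}. For every $\cF_T$-measurable $z_T\in L^2(\Omega\times G)$ there is a progressively measurable control $u$ such that the solution $(z,Z)$ to \eqref{back} satisfies $z(0)=0$, and
$$
\E\,u(t,x)^2\le C^2\,\E|z_T|^2_{L^2(G)}\qquad\text{for a.e. }(t,x)\in D.
$$
\end{theorem}

When the noise coefficient is smooth in space, the observation set may itself be random. It need not be adapted.

\begin{theorem}\label{th3}
Assume in addition that $a_3\in L^\infty_\F(0,T;H^l(G))$ for some $l>n/2+2$. Let $\gamma>0$ and let $\cT\subset(0,T)$ have positive measure. There is $C>0$ such that
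$$
\|y(T)\|^2\le C\,\E\int_{\mathbf D(\omega)}y^2\,dxdt
$$
for every solution to \eqref{eq} and every measurable $\mathbf D\subset\Omega\times Q$ which almost surely satisfies $|\mathbf D(\omega)_t|\ge\gamma$ for a.e.\ $t\in\cT$.
\end{theorem}

\begin{remark}
The difference of two solutions to a semilinear equation with drift $F(y,\nabla y)$ and noise $H(y)\,dW$, where $F$ and $H$ are globally Lipschitz, solves \eqref{eq}. In general its coefficient $a_3$ is only bounded. Theorem \ref{th1} therefore gives Lipschitz stability in the inverse state problem of \cite[Section 2.1]{LWa} when the measurement is taken on any set of positive measure.
\end{remark}

The proof works with the deterministic function $\rho$, although $\rho$ solves no closed equation. A Carleman estimate with a Gaussian weight shows that a growth bound $e^N$ on a cylinder limits the vanishing order of $\rho$ to $CN$ near the top of that cylinder. We then show that most points lie in smaller cylinders on which the bound improves to $e^{N/2}$. This halving idea comes from the elliptic work of Logunov and Malinnikova \cite{Log,LM}. Here the shape of the cylinders changes with $N$, and a porosity argument replaces the monotonicity of the doubling index. Repeated halving loses only a factor $e^{CN}$, which is what the telescoping method of \cite{Mi,PW} can absorb.

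The usual alternatives do not reach Theorem \ref{th1}. Spectral inequalities and analyticity are unavailable for these coefficients. The substitution $y\mapsto y\exp(-\int a_3\,dW)$ removes the noise, and we use it for Theorem \ref{th3}, but it differentiates $a_3$ in space.

Section \ref{S2} contains a splitting lemma that transfers Carleman estimates to It\^o processes. We apply it twice in Section \ref{S3}. Section \ref{S4} proves the Remez-type inequality, and Section \ref{S5} the three theorems.

\section{A splitting lemma for a stochastic parabolic operator}\label{S2}

Write $\cL=\partial_t-\dv(A\nabla\,\cdot\,)$. For a bounded interval $I=(t_0,t_1)$ and a bounded $C^2$ domain $O$, let
$$
\cW=H^1(I;L^2(O))\cap L^2(I;H^2(O)\cap H^1_0(O)).
$$
In Sections \ref{S2} and \ref{S3} we consider solutions to
\begin{equation}\label{U}
dU-\dv(A\nabla U)\,dt=f\,dt+g\,dW\ \text{ in }I\times O,\qquad U|_{\partial O}=0,\qquad U(t_0)=0,
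\end{equation}
with $f,g\in L^2_\F(I;L^2(O))$. Double integrals are over $I\times O$ unless marked otherwise.

\begin{lemma}\label{split}
Let $A$ satisfy \eqref{A} in $I\times O$. Let $\theta>0$, $\mu\ge1$ and $0\le\chi\le1$ be deterministic $C^2$ functions on $\overline{I\times O}$. Put $\psi=\theta\mu^{1/2}$ and assume that
\begin{equation}\label{cond}
|\partial_t\log\psi|+|\nabla\log\psi|^2+|\partial_t\chi|+|\nabla\chi|^2+|\nabla^2\chi|\le C_0\mu .
\end{equation}
Let $U$ solve \eqref{U}, with $\chi U=U$ and $\chi g=g$. Then $U=u+w$, where $u$ and $w$ vanish wherever $\chi$ does, $u\in\cW$ almost surely, $u(t_0)=0$, and
\begin{equation}\label{spl}
\sup_{t\in\bar I}\E\int_O\theta^2\mu w^2dx+\E\iint\theta^2\big(\mu|\nabla w|^2+\mu^2w^2+|\cL u|^2\big)\le C\,\E\iint\theta^2(f^2+\mu g^2),
\end{equation}
with $C=C(n,K,C_0)$.
\end{lemma}

\begin{remark}
No derivative of $g$ appears in \eqref{spl}. Stochastic Carleman estimates with this feature were obtained by X.~Liu \cite{Liu} through a duality argument.
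\end{remark}

\begin{proof}[Proof of Lemma \ref{split}]
Let $\Lambda=C_0+2KC_0+1$, and let $w_0$ solve
$$
dw_0-\dv(A\nabla w_0)\,dt+\Lambda\mu w_0\,dt=g\,dW,\qquad w_0|_{\partial O}=0,\qquad w_0(t_0)=0 .
$$
By It\^o's formula,
$$
\frac d{dt}\E\int\psi^2w_0^2=\E\int\Big[2\psi\psi_tw_0^2-2\psi^2A\nabla w_0\cdot\nabla w_0-4\psi w_0A\nabla\psi\cdot\nabla w_0-2\Lambda\mu\psi^2w_0^2+\psi^2g^2\Big].
$$
The third term is at most $\psi^2A\nabla w_0\cdot\nabla w_0+4KC_0\mu\psi^2w_0^2$. Hence
\begin{equation}\label{w0}
\sup_t\E\int\psi^2w_0^2+\E\iint\psi^2\big(|\nabla w_0|^2+\mu w_0^2\big)\le C\,\E\iint\psi^2g^2 .
\end{equation}
Set $w=\chi w_0$ and $u=U-w$. The stochastic integrals cancel because $\chi g=g$, so that, almost surely,
$$
\cL u=f+\Lambda\mu\chi w_0-\chi_tw_0+2A\nabla\chi\cdot\nabla w_0+\dv(A\nabla\chi)w_0 .
$$
The right-hand side is in $L^2$, and $u$ has zero initial and boundary data. Thus $u\in\cW$ by parabolic regularity. By \eqref{cond},
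$$
|\cL u|+\mu^{1/2}|\nabla w|\le|f|+C\big(\mu|w_0|+\mu^{1/2}|\nabla w_0|\big),
$$
and \eqref{spl} follows from \eqref{w0}.
\end{proof}

\section{Carleman estimates for stochastic parabolic equations}\label{S3}

The first estimate is local. Let $B_r$ be the ball of radius $r$ centred at $0$. Given $\lambda\ge1$ and $0<\alpha<1/\lambda$, take $I=(\alpha-1/\lambda,0)$ and $O=B_2$, and define
\begin{equation}\label{weights}
\begin{gathered}
\tau=\alpha-t,\qquad\zeta=\lambda\tau\in(0,1],\qquad h=2\lambda(\zeta^{1/2}-\log\zeta),\\
\theta=\tau^{1/2}\exp\Big(h-\frac{|x|^2}{8\tau}\Big),\qquad\mu=\frac\lambda\tau+\frac{|x|^2}{\tau^2}\ge\lambda^2 .
\end{gathered}
\end{equation}

\begin{remark}
Convexified Gaussian weights of this type are due to Escauriaza and Fern\'andez \cite{EF}. The shift $\alpha$, and the use of the resulting term at $t=0$, are from \cite{EFV}. For the self-similar variables used below, see also \cite{KT}.
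\end{remark}

\begin{lemma}\label{carl}
There are $\e_0>0$ and $C$, depending only on $n$, with the following property. Suppose that $A(0,0)=\mathrm{Id}$ and that $A$ has Lipschitz constant at most $\e_0$ on $\overline{I\times B_2}$. If $U$ solves \eqref{U}, and $U$ and $g$ vanish for $|x|\ge1$, then
\begin{equation}\label{C1}
\E\iint\theta^2\big(\mu^{1/2}|\nabla U|^2+\mu^{3/2}U^2\big)\le C\,\E\iint\theta^2(f^2+\mu g^2)+\frac{C\lambda}\alpha\,\E\int\theta^2U^2\big|_{t=0}\,dx .
\end{equation}
\end{lemma}

\begin{proof}
In Steps 1--3 we prove that
\begin{equation}\label{Cdet}
\iint\theta^2\big(\mu^{1/2}|\nabla u|^2+\mu^{3/2}u^2\big)\le C\iint\theta^2|\cL u|^2+\frac{C\lambda}\alpha\int\theta^2u^2\big|_{t=0}\,dx
\end{equation}
for $u\in\cW$ vanishing near $\partial B_2$ and at the initial time. By density we may assume that $u$ is smooth. We take $\e_0\le1/6$, so that $|A-\mathrm{Id}|\le1/2$.

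\medskip
{\bf Step 1.} Put $s=-\log\tau$, $\xi=x/\sqrt\tau$ and
$$
v(s,\xi)=\tau^{n/4}e^{h-|\xi|^2/8}u,\qquad F=\tau^{1+n/4}e^{h-|\xi|^2/8}\cL u .
$$
Until the end of Step 3, spatial derivatives, integrals and the $L^2$ norm $|\cdot|_2$ refer to $\xi$, and a prime denotes $d/ds$. We have
$$
h'=\lambda(2-\zeta^{1/2}),\qquad h''=\tfrac12\lambda\zeta^{1/2}.
$$
The operator $\tau\cL$ becomes $\partial_s+\frac12\xi\cdot\nabla-\dv(A\nabla\,\cdot\,)$, and conjugation replaces $\nabla$ by $\nabla+\xi/4$. This gives
$$
F=\partial_sv+\beta\cdot\nabla v+Sv+\tfrac12(\dv\beta)v,
$$
where
$$
\beta=\tfrac12(\mathrm{Id}-A)\xi,\qquad Sv=-\dv(A\nabla v)+(q-h')v,\qquad q=\tfrac18|\xi|^2-\tfrac1{16}A\xi\cdot\xi\ge\tfrac1{32}|\xi|^2 .
$$
Set
$$
\ell=(\lambda+|\xi|^2)^{1/2},\qquad\kappa=\sqrt\tau\,\ell=(\zeta+|x|^2)^{1/2}\le\sqrt5,\qquad\mathcal E=|\nabla v|^2+\ell^2v^2 .
$$
Since $|t|\le\tau\le\zeta^{1/2}$, the assumptions on $A$ yield
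\begin{equation}\label{errA}
|A-\mathrm{Id}|+|\partial_sA|+|\xi||\nabla A|+|\nabla\beta|\le C\e_0\kappa,\qquad|\nabla q|\le C|\xi| .
\end{equation}

{\bf Step 2.} Integration by parts gives
$$
2\int Sv\,(\partial_sv+\beta\cdot\nabla v)=\frac d{ds}\int\big[A\nabla v\cdot\nabla v+(q-h')v^2\big]+h''|v|_2^2+\int\mathcal R,
$$
where, with $A=(a^{jk})$ and summation over repeated indices,
$$
\mathcal R=-\partial_sA\nabla v\cdot\nabla v+2a^{jk}(\partial_k\beta_i)\partial_jv\,\partial_iv-\partial_i(\beta_ia^{jk})\partial_jv\,\partial_kv-\big[\partial_sq+\dv((q-h')\beta)\big]v^2 .
$$
By \eqref{errA}, $|\mathcal R|+(\dv\beta)^2v^2\le C\e_0\kappa\mathcal E$. We expand the square of $F-\frac12(\dv\beta)v$ and integrate in $s$ up to $s_1=-\log\alpha$. As $v$ vanishes at the initial time and $h'\le2\lambda$, we obtain
\begin{equation}\label{sq}
\int\big(|Sv|_2^2+h''|v|_2^2\big)ds\le2\int|F|_2^2\,ds+2\lambda|v(s_1)|_2^2+C\e_0\iint\kappa\mathcal E\,d\xi ds .
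\end{equation}

{\bf Step 3.} Multiply $Sv$ by $\ell v$ and integrate. Since $|\nabla\ell|\le1\le\ell$ and $q\ge|\xi|^2/32$,
$$
\int\ell\mathcal E\le C|Sv|_2|\ell v|_2+C\lambda\int\ell v^2 .
$$
Now $|\ell v|_2^2\le\int\ell\mathcal E$, and $\lambda\ell\le\e\ell^3+C_\e\lambda^{3/2}$ for every $\e>0$. Hence $\int\ell\mathcal E\le C|Sv|_2^2+C\lambda^{3/2}|v|_2^2$. Because $\tau\le1$ and $\sqrt\tau\lambda^{3/2}=2h''$, it follows that
$$
\int\kappa\mathcal E\,d\xi\le C\big(|Sv|_2^2+h''|v|_2^2\big).
$$
For small $\e_0$, this and \eqref{sq} give
$$
\iint\kappa\mathcal E\,d\xi ds\le C\int|F|_2^2\,ds+C\lambda|v(s_1)|_2^2 .
$$
To return to $(t,x)$, use
$$
d\xi ds=\tau^{-1-n/2}dxdt,\quad\ell^2=\tau\mu,\quad\kappa=\tau\mu^{1/2},\quad v^2=\tau^{n/2-1}\theta^2u^2,\quad\big|\nabla v+\tfrac14\xi v\big|^2=\tau^{n/2}\theta^2|\nabla_xu|^2 .
$$
The result is \eqref{Cdet}.

\medskip
{\bf Step 4.} Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Since $\tau\mu\ge\lambda\ge1$, condition \eqref{cond} holds with $C_0=C_0(n)$. Write $U=u+w$ as in Lemma \ref{split}, apply \eqref{Cdet} to each sample path of $u$, and take expectations. We have $\mu\ge1$ everywhere and $\lambda/\alpha\le\mu$ at $t=0$. So \eqref{spl} bounds the term with $\cL u$ and all terms with $w$, and \eqref{C1} follows.
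\end{proof}

We also need observability from a ball, with an explicit cost on short intervals.

\begin{lemma}\label{glob}
Let $B\Subset G$ be a ball. There is $C=C(G,B,K)$ such that, for every solution to \eqref{eq} and every interval $(t_1,t_2)\subset(0,T)$ of length $\delta\le1$,
$$
\|y(t_2)\|^2\le e^{C/\delta}\int_{t_1}^{t_2}\!\!\int_B\rho^2\,dxdt .
$$
\end{lemma}

\begin{proof}
We use the Carleman estimate of Fursikov and Imanuvilov \cite{FI}, whose dependence on $\delta$ is recorded in \cite{GT}. It provides a positive $\beta_0\in C^2(\bar G)$ and constants $s_0\ge1$ and $C$, depending only on $G,B,K$, with the following property. For $s\ge s_0$ put
$$
\varphi(t)=\frac{s\delta}{(t-t_1)(t_2-t)},\qquad\theta=e^{-\varphi\beta_0},\qquad\mu=\varphi^2 .
$$
Then every $u\in\cW$ on $(t_1,t_2)\times G$ satisfies
\begin{equation}\label{FI}
\iint\theta^2\big(\mu^{1/2}|\nabla u|^2+\mu^{3/2}u^2\big)\le C\iint\theta^2|\cL u|^2+C\int_{t_1}^{t_2}\!\!\int_B\theta^2\mu^{3/2}u^2 .
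\end{equation}

For small $\e>0$, take a smooth $\eta(t)$ supported in $[t_1+2\e,t_2-3\e]$ and equal to $1$ on $[t_1+4\e,t_2-4\e]$. Take also a smooth $\chi(t)$ equal to $1$ for $t\le t_2-3\e$ and to $0$ for $t\ge t_2-2\e$. Both have values in $[0,1]$ and derivatives bounded by $2/\e$. On $(t_1+\e,t_2-\e)\times G$, condition \eqref{cond} holds with $C_0$ independent of $s$, $\delta$ and $\e$.

Apply Lemma \ref{split} there to $U=\eta y$, for which $f=a_1\cdot\nabla U+a_2U+\eta'y$ and $g=a_3U$. Extend $u$ and $w$ by zero in time and use \eqref{FI} for $u$. This gives
$$
\E\iint\theta^2\big(\mu^{1/2}|\nabla U|^2+\mu^{3/2}U^2\big)\le C\,\E\iint\theta^2\big(|\nabla U|^2+\mu U^2+|\eta'y|^2\big)+C\,\E\int_{t_1}^{t_2}\!\!\int_B\theta^2\mu^{3/2}U^2 .
$$
Since $\mu^{1/2}\ge4s$, the terms in $U$ in the first integral on the right are absorbed once we fix $s=s(G,B,K)$ large. As $\e\to0$, $\theta\eta'\to0$ uniformly. Finally, $\theta^2\mu^{3/2}\le C$ everywhere, while $\theta^2\mu^{3/2}\ge e^{-C/\delta}$ on the middle third of the interval, where also $\|y(t)\|\ge C^{-1}\|y(t_2)\|$.
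\end{proof}

\section{Propagation of smallness from measurable sets}\label{S4}

In this section constants depend only on $n$ and $K$, unless stated otherwise. For Lipschitz $\phi$ with compact spatial support in $G$, It\^o's formula gives
\begin{equation}\label{en}
\frac d{dt}\int\phi^2\rho^2dx+K^{-1}\E\int\phi^2|\nabla y|^2dx\le C\int\big(\phi^2+|\nabla\phi|^2+|\phi\phi_t|\big)\rho^2dx .
\end{equation}
Note also that $|\nabla\rho|^2\le\E|\nabla y|^2$. For $X=(t,x)$, $r>0$ and $N\ge1$, define
\begin{gather*}
m(X,r)=|\rho(t,\cdot)|_{L^2(B_r(x))},\qquad M_N(X,r)=\max_{t-r^2/N\le t'\le t}m((t',x),r),\\
\cC_N(X,r)=[t-r^2/N,t]\times\overline{B_r(x)},\qquad\cQ_N(X,r)=(t-\nu r^2/N,t)\times B_r(x).
\end{gather*}
The constants $\nu\le1/2$, $\Gamma\ge2$ and $r_*\le1$ are fixed in Lemma \ref{order}.

\begin{definition}
A pair $(X,r)$ is $N$-regular if $r\le r_*$, $\cC_N(X,\Gamma r)\subset Q$ and
$$
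0<M_N(X,\Gamma r)\le e^Nm(X,r).
$$
We call $\cQ_N(X,r)$ its cell.
\end{definition}

The first lemma is a mean-square version of the two-sphere one-cylinder inequality of \cite{EFV}.

\begin{lemma}\label{order}
There are $\nu,\Gamma,r_*,N_*$ and $C_1\ge1$ such that, if $(X,r)$ is $N$-regular and $N\ge N_*$, then
$$
m(X',r')\ge\Big(\frac{r'}{2r}\Big)^{C_1N}M_N(X,\Gamma r)\qquad\text{for all }X'\in\overline{\cQ_N(X,r)},\ 0<r'\le r .
$$
\end{lemma}

\begin{proof}
Write $X=(t,x)$, $m=m(X,r)$ and $M=M_N(X,\Gamma r)$.

\medskip
{\bf Step 1.} In \eqref{en} take
$$
\phi=\big(e^{-2N\operatorname{dist}(\cdot,B_r(x))/r}-e^{-2N}\big)_+ .
$$
It is supported in $\overline{B_{2r}(x)}$, satisfies $\phi\ge1/2$ on $B_r(x)$, and $|\nabla\phi|\le2Nr^{-1}(\phi+e^{-2N})$. Thus $\Phi=\int\phi^2\rho^2$ obeys $\Phi'\le C(N/r)^2(\Phi+e^{-4N}M^2)$. Fix $\nu\le1/2$ with $2C\nu\le1$. For $0\le t-t''\le2\nu r^2/N$, Gronwall's inequality gives
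$$
\tfrac14m^2\le e^N\big(m((t'',x),2r)^2+e^{-4N}M^2\big).
$$
Since $M\le e^Nm$, for $N\ge3$ we deduce that
\begin{equation}\label{earlier}
m((t'',x),2r)\ge e^{-2N}M\qquad\text{whenever }0\le t-t''\le2\nu r^2/N .
\end{equation}

{\bf Step 2.} Let $\delta\le1/(6\sqrt K)$ be a constant to be chosen. Put
$$
R=r/\delta,\qquad\Gamma=1+2\sqrt K/\delta,\qquad\lambda=2N/\nu .
$$
Write $X'=(t',x')$ and introduce new coordinates through the map
$$
(\tilde t,\tilde x)\mapsto\big(t'+R^2\tilde t,\ x'+RA(X')^{1/2}\tilde x\big).
$$
It sends $[-1/\lambda,0]\times\overline{B_2}$ into $\cC_N(X,\Gamma r)$. In these coordinates, with the rescaled Brownian motion, the equation keeps its form and $A(0,0)=\mathrm{Id}$. The Lipschitz constant of $A$ and the bounds on $a_1,a_2,a_3$ are at most $CR$. We choose $r_*$, after $\delta$, so that these are at most $\e_0$. All spatial $L^2$ norms change by one common factor, so we keep the notation $m$ and $M$. The constants $C$ in the rest of the proof do not depend on $\delta$.

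Let $\sigma=\delta r'/(\sqrt Kr)\le\delta$. The image of $B_\sigma$ lies in $B_{r'}(x')$. We use the weights \eqref{weights} with $\alpha=\sigma^3/\lambda$. Let $U=\eta(\zeta)\chi_0(\tilde x)y$, where $\eta$ is a cutoff with $\eta=1$ on $[0,1/2]$ and $\eta(1)=0$, and $\chi_0\in C_c^\infty(B_1)$ equals $1$ on $B_{1/2}$. Then $U$ solves \eqref{U} with
$$
g=a_3U,\qquad f=a_1\cdot\nabla U+a_2U+f_0,\qquad|f_0|\le C\lambda(|y|+|\nabla y|)\mathbf 1_{B_1}.
$$
On the support of $f_0$ we have $\zeta\ge1/2$ or $|\tilde x|\ge1/2$. There
$$
\theta^2\le\big(e^4\zeta^{-4}e^{-|\tilde x|^2/(4\zeta)}\big)^\lambda\le C^\lambda .
$$
By \eqref{en}, $\E\iint\theta^2f_0^2\le C^\lambda M^2$. At $\tilde t=0$,
$$
\alpha^{-1}\theta^2\le\big(e^4\sigma^{-12}e^{-|\tilde x|^2/(4\sigma^3)}\big)^\lambda,
$$
which is at most $C^\lambda$ for $|\tilde x|\ge\sigma$. Now apply Lemma \ref{carl}. Since $\mu^{1/2}\ge\lambda$, the terms containing $a_1,a_2,a_3$ are absorbed if $N_*$ is large. We obtain
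\begin{equation}\label{up}
\E\iint\theta^2U^2\le C^\lambda\big(M^2+\sigma^{-12\lambda}m(X',r')^2\big).
\end{equation}

{\bf Step 3.} Consider the region $\delta^2\le\zeta\le2\delta^2$, $|\tilde x|\le3\sqrt K\delta$. There $U=y$ and
$$
\theta^2\ge\delta^2\lambda^{-1}(2\delta^2)^{-4\lambda}e^{-9K\lambda/4}.
$$
Its time interval has length $\delta^2/\lambda$. In the original coordinates, its time slices contain $B_{2r}(x)$, and its times lie within $2r^2/\lambda=\nu r^2/N$ of $t'$. So \eqref{earlier} applies. As $N\le\lambda$, we get
\begin{equation}\label{down}
\E\iint\theta^2U^2\ge C^{-\lambda}\delta^{-4\lambda}M^2 .
\end{equation}
Let $C$ be the larger of the constants in \eqref{up} and \eqref{down}, and fix $\delta$ with $\delta^{-4}\ge2C^2$. The two inequalities then give $m(X',r')\ge\sigma^{6\lambda}M$, which is the assertion.
\end{proof}

The next lemma finds pairs with a smaller index near a given point, at many scales.

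\begin{lemma}\label{holes}
There are $N_0\ge N_*$, $C_2\geq2$ and a power of two $L\le e^{N_0/2}$ with the following property. Let $(X,r)$ be $N$-regular, let $\max\{N/2,N_0\}\le N'\le N$, let $Z\in\cQ_N(X,r)$, and let $k\ge1$ be an integer. Then, for at least $k/2$ of the radii $s=2^{-i}r$, $1\le i\le k$, there is an $N'$-regular pair $(Y,s/L)$ such that
$$
\cC_{N'}(Y,\Gamma s/L)\subset\cC_N(Z,2s)\subset\cC_N(X,\Gamma r),\qquad m(Y,s/L)\ge e^{-C_2kN}m(X,r).
$$
\end{lemma}

\begin{proof}
Put $M=M_N(X,\Gamma r)$ and $\Phi(s)=M_N(Z,s)$ for $s\le r$. The function $\Phi$ is nondecreasing and $\Phi(r)\le M$. By Lemma \ref{order},
\begin{equation}\label{Phi}
\Phi(2^{-k}r)\ge e^{-2kC_1N}M .
\end{equation}
Hence at least $k/2$ of the radii $s=2^{-i}r$ satisfy
\begin{equation}\label{goodscale}
\Phi(2s)\le e^{4C_1N}\Phi(s).
\end{equation}
Fix such an $s$. Choose an integer $p>16C_1+1$, a power of two $L\ge p\Gamma+1$, and $N_0\ge N_*$ with $e^{N_0/4}\ge(3L)^{n/2}$. Put $\sigma=s/L$.

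For $R\ge1$, a ball of radius $R\sigma$ is covered by at most $(3R)^n$ balls of radius $\sigma$ with centres in it. So there is $Y_1\in\cC_N(Z,s)$ with $m(Y_1,\sigma)\ge e^{-N/4}\Phi(s)>0$. If $(Y_j,\sigma)$ violates the inequality in the definition of $N'$-regularity, the same covering gives $Y_{j+1}\in\cC_{N'}(Y_j,\Gamma\sigma)$ with
$$
m(Y_{j+1},\sigma)\ge(3\Gamma)^{-n/2}e^{N'}m(Y_j,\sigma)\ge e^{N/4}m(Y_j,\sigma).
$$
We have $s+(p\Gamma+1)\sigma\le2s$ and $s^2/N+p\Gamma^2\sigma^2/N'\le4s^2/N$. Thus during the first $p$ steps all the cylinders $\cC_{N'}(Y_j,\Gamma\sigma)$, and the ball of radius $\sigma$ at $Y_{p+1}$, stay in $\cC_N(Z,2s)$.

If $p$ steps were possible, then $\Phi(2s)\ge m(Y_{p+1},\sigma)\ge e^{(p-1)N/4}\Phi(s)$, contrary to \eqref{goodscale}. So $(Y_j,\sigma)$ is $N'$-regular for some $j\le p$. It satisfies $m(Y_j,\sigma)\ge e^{-N/4}\Phi(s)$, and \eqref{Phi} gives the last claim with $C_2=2C_1+1$.
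\end{proof}

At the index $N_0$ we can conclude by compactness. The argument at a density point is that of de Figueiredo and Gossez \cite{DG}.

\begin{lemma}\label{base}
For each $\gamma\in(0,1)$ there is $c_\gamma=c(n,K,\gamma)>0$ such that
$$
\int_D\rho\,dxdt\ge c_\gamma r^{n/2+2}m(X,r)
$$
whenever $(X,r)$ is $N_0$-regular and $D$ is a measurable subset of its cell $\cQ$ with $|D|\ge\gamma|\cQ|$.
\end{lemma}

\begin{proof}
Suppose not. Rescale each counterexample parabolically to $X=0$, $r=1$, and normalize it by $M_{N_0}(0,\Gamma)=1$. The bounds \eqref{A} and \eqref{low} are preserved. We get solutions $y_k$ to possibly different equations, and subsets $D_k$ of the fixed cell $\cQ$, with $|D_k|\ge\gamma|\cQ|$ and $\int_{D_k}\rho_k\to0$.

By \eqref{en}, $\E\int_\cQ|\nabla y_k|^2\le C$. Hence $\rho_k^2$ is bounded in $L^1_tW^{1,1}(B_1)$. It\^o's formula gives, with the index $k$ omitted,
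$$
\partial_t\rho^2=\dv(A\nabla\rho^2)+\E\big[-2A\nabla y\cdot\nabla y+2y\,a_1\cdot\nabla y+(2a_2+a_3^2)y^2\big].
$$
So $\partial_t\rho_k^2$ is bounded in $L^1_tH^{-l}(B_1)$ for $l>n/2+1$. By \cite[Corollary 4]{Si}, these two bounds make $\{\rho_k^2\}$ relatively compact in $L^1(\cQ)$. Along a subsequence, $\rho_k\to\rho_\infty$ in $L^2(\cQ)$ and almost everywhere. Then $\int_{D_k}\rho_\infty\to0$, so $\rho_\infty$ vanishes on a set of measure at least $\gamma|\cQ|$.

Let $(t_0,x_0)\in\cQ$ be a density point of this set for the parabolic metric. For small $s$, put $P_s=(t_0-s^2,t_0)\times B_s(x_0)$, and let $J(s)$ be the average of $\rho_\infty^2$ over $P_s$. By \eqref{en} with a space-time cutoff,
$$
\sup_{t_0-s^2<t<t_0}\int_{B_s(x_0)}\rho_k^2+\int_{P_s}|\nabla\rho_k|^2\le Cs^{-2}\int_{P_{2s}}\rho_k^2 .
$$
The parabolic Sobolev inequality with $p=2+4/n$, followed by Fatou's lemma, yields
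$$
\Big(\frac1{|P_s|}\int_{P_s}\rho_\infty^p\Big)^{2/p}\le CJ(2s).
$$
By H\"older's inequality,
$$
J(s)\le C\Big(\frac{|P_s\cap\{\rho_\infty\ne0\}|}{|P_s|}\Big)^{1-2/p}J(2s).
$$
The factor in front of $J(2s)$ tends to zero with $s$. Therefore $J(s)$ vanishes faster than every power of $s$. On the other hand, Lemma \ref{order} for $\rho_k$ gives $J(s)\ge C^{-1}(s/2)^{2C_1N_0}$ in the limit, a contradiction.
\end{proof}

We come to the Remez-type inequality. What matters is that its exponent is linear in $N$.

\begin{proposition}\label{remez}
For each $\gamma\in(0,1)$ there is $C=C(n,K,\gamma)$ such that
$$
\int_D\rho\,dxdt\ge e^{-CN}r^{n/2+2}m(X,r)
$$
whenever $N\ge N_0$, $(X,r)$ is $N$-regular, and $D$ is a measurable subset of its cell $\cQ$ with $|D|\ge\gamma|\cQ|$.
\end{proposition}

\begin{proof}
By Lemma \ref{base} we may assume that $N>N_0$. Write $\cC=\cC_N(X,\Gamma r)$, so that $|\cC|\le C|\cQ|$.

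\medskip
{\bf Step 1.} For an index $N'$, consider the metric
$$
d_{N'}\big((t,x),(t',x')\big)=\max\big\{|x-x'|,\ (N'|t-t'|)^{1/2}\big\}.
$$
Its balls of radius $R$ have measure $c_nR^{n+2}/N'$. The \emph{core} of an $N'$-regular pair $(Y,\sigma)$ is the open $d_{N'}$-ball of radius $\sqrt\nu\,\sigma/8$ about the centre of its cell. The fivefold dilate of the core lies in the cell, and the measures of the core and the cell are comparable.

Set $N^{(j)}=\max\{2^{-j}N,N_0\}$, and let $J$ be the first $j$ with $N^{(j)}=N_0$. For an integer $k$ to be chosen, put
$$
k_j=k(j+1)^2,\qquad S_j=C_2\sum_{i<j}k_iN^{(i)}.
$$
Since $\sum_i(i+1)^22^{-i}<\infty$,
\begin{equation}\label{SJ}
S_J\le CkN .
\end{equation}
For $1\le j\le J$, let $\mathcal P_j$ be the family of all $N^{(j)}$-regular pairs $(Y,\sigma)$ such that $r/\sigma$ is a power of two and
$$
\cC_{N^{(j)}}(Y,\Gamma\sigma)\subset\cC,\qquad\sigma\ge e^{-S_j}r,\qquad m(Y,\sigma)\ge e^{-S_j}m(X,r).
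$$
Let $O_j$ be the union of their cores. Put also $\mathcal P_0=\{(X,r)\}$ and $O_0=\cQ$.

\medskip
{\bf Step 2.} We claim that
\begin{equation}\label{loss}
|O_j\setminus O_{j+1}|\le C|\cQ|/k_j,\qquad0\le j<J .
\end{equation}
The argument is a simple form of the smallness of mean porous sets \cite{KR}. Let $F=O_j\setminus O_{j+1}$, which we may assume nonempty. Put $d=d_{N^{(j+1)}}$, $s_i=2^{-i}r$ and $c_0=\sqrt\nu/(16L)$. Denote by $V_i(Z)$ the closed $d$-ball of radius $2s_i$ about $Z$, and let
$$
H_i=\{Y\in\cC:\ c_0s_i\le d(Y,F)\le2s_i\}.
$$
Each point belongs to at most $C$ of the sets $H_i$. Hence $\sum_i|H_i|\le C|\cQ|$.

A point $Z\in F$ lies in the cell of a pair in $\mathcal P_j$. Apply Lemma \ref{holes} to that pair, with $N^{(j)}$, $N^{(j+1)}$ and $k_j$ in place of $N$, $N'$ and $k$. The pairs it produces belong to $\mathcal P_{j+1}$, because $2^{-k_j}/L\ge e^{-C_2k_jN^{(j)}}$. So, for at least $k_j/2$ values of $i$, the set $V_i(Z)\cap\cC$ contains a core of radius $2c_0s_i$ that is disjoint from $F$. The concentric ball of radius $c_0s_i$ then lies in $H_i$. Consequently
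$$
\sum_i\frac{|V_i(Z)\cap H_i|}{|V_i(Z)|}\ge\frac{k_j}C\qquad\text{for every }Z\in F .
$$
Integrating over $F$ and using Fubini's theorem, we find $k_j|F|\le C\sum_i|H_i|$. This proves \eqref{loss}.

\medskip
{\bf Step 3.} By \eqref{loss}, $|\cQ\setminus O_J|\le C|\cQ|/k$. Fix $k=k(n,K,\gamma)$ so that this is at most $\gamma|\cQ|/2$. Vitali's covering lemma gives disjoint cores of pairs in $\mathcal P_J$ whose fivefold dilates cover $O_J$. The corresponding cells $\cQ_i$ satisfy
$$
\sum_i|\cQ_i|\le C|\cQ|,\qquad\sum_i|D\cap\cQ_i|\ge|D\cap O_J|\ge\gamma|\cQ|/2 .
$$
Hence $|D\cap\cQ_i|\ge C^{-1}\gamma|\cQ_i|$ for some $i$. Lemma \ref{base}, applied in this cell, gives
$$
\int_D\rho\,dxdt\ge c\,e^{-(n/2+3)S_J}r^{n/2+2}m(X,r)
$$
with $c=c(n,K,\gamma)>0$. We conclude by \eqref{SJ}.
\end{proof}

\section{Proofs of Theorems \ref{th1}--\ref{th3}}\label{S5}

\begin{lemma}\label{interp}
For each $\gamma>0$ there are $\eta>0$ and $C_3\geq 1$, depending only on $G,K,\gamma$, with the following property. Let $I=(t_1,t_2)\subset(0,T)$ have length $\delta\le1$, and let $D\subset I\times G$ be measurable with
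$$
|\{t\in I:|D_t|<\gamma\}|\le\eta\delta .
$$
Then every solution to \eqref{eq} on $I$ satisfies
\begin{equation}\label{int}
\|y(t_2)\|\le e^{-1/\delta}\|y(t_1)\|+e^{C_3/\delta}\int_D\rho\,dxdt .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\|y(t_1)\|<e^{1/\delta}\|y(t_2)\|$. Then
\begin{equation}\label{apriori}
\|y(t)\|\le Ce^{1/\delta}\|y(t_2)\|\qquad\text{for }t\in I .
\end{equation}
Choose a compact connected set $G'\subset G$ with $|G\setminus G'|\le\gamma/2$, and $r\le r_*$ with $\Gamma r<\operatorname{dist}(G',\partial G)$. Choose $x_1,\dots,x_p\in G'$, with repetitions allowed, such that the balls $B_r(x_i)$ cover $G'$ and $|x_{i+1}-x_i|<r$.

By Lemma \ref{glob} there is $t^*\in(t_1+\delta/2,t_2)$ for which, with $X_i=(t^*,x_i)$, the inequality
\begin{equation}\label{chain}
m(X_i,r)\ge e^{-C/\delta}\|y(t_2)\|
\end{equation}
holds for $i=1$. Suppose that it holds for some $i$. By \eqref{apriori}, there is a constant $C'$ such that $(X_i,r)$ is $N$-regular, with $\Gamma^2r^2/N\le\delta/2$, for every $N\ge C'/\delta$. Lemma \ref{order} with $X'=X_{i+1}$ and $r'=r$ then gives \eqref{chain} for $i+1$, with a larger constant.

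Thus there is $C''=C''(G,K,\gamma)\geq N_0$ such that all the pairs $(X_i,r)$ satisfy \eqref{chain} and are $N$-regular for $N=C''/\delta$. Their cells share one time interval $I'\subset I$, of length $\nu r^2\delta/C''$. Set $\eta=\nu r^2/(2C'')$. Then $|D_t|\ge\gamma$ on at least half of $I'$, so that $|D\cap(I'\times G')|\ge\gamma|I'|/4$. One of the $p$ cells therefore meets $D$ in a set of measure at least $\gamma|I'|/(4p)$. Proposition \ref{remez} and \eqref{chain} give $\int_D\rho\ge e^{-C_3/\delta}\|y(t_2)\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Choose $\gamma>0$ such that $\cT=\{t:|D_t|\ge\gamma\}$ has positive measure. Let $\eta$ and $C_3$ be given by Lemma \ref{interp}, and put $q=C_3/(C_3+1)$. Take a density point $t_*\in(0,T)$ of $\cT$, and $\ell\le\min\{1,T-t_*\}$ such that
$$
|(t_*,t_*+s)\setminus\cT|\le\eta(1-q)s\qquad\text{for }0<s\le\ell .
$$
Set $\tau_j=t_*+q^j\ell$. The interval $I_j=(\tau_{j+1},\tau_j)$ has length $\delta_j=(1-q)q^j\ell$, and $|I_j\setminus\cT|\le\eta\delta_j$. Since $(C_3+1)/\delta_j=C_3/\delta_{j+1}$, inequality \eqref{int} reads
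$$
e^{-C_3/\delta_j}\|y(\tau_j)\|-e^{-C_3/\delta_{j+1}}\|y(\tau_{j+1})\|\le\int_{D\cap(I_j\times G)}\rho\,dxdt .
$$
The norms $\|y(\tau_j)\|$ are bounded. Summing over $j\ge0$ gives
$$
\|y(\tau_0)\|\le e^{C_3/\delta_0}\int_D\rho\,dxdt,
$$
and the energy estimate between $\tau_0$ and $T$ yields \eqref{obs}. If $T\le1$ and $\cT$ has full measure, we take $t_*=0$ and $\ell=T$. The constant is then $e^{C_3(C_3+1)/T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Here $\cF_0$ is trivial. For solutions $y$ to \eqref{eq} and $(z,Z)$ to \eqref{back}, It\^o's formula gives
\begin{equation}\label{dual}
\E\int_Gy(T)z_T\,dx-\int_Gy(0)z(0)\,dx=\E\int_Dyu\,dxdt .
\end{equation}
By \eqref{obs}, the map $y|_D\mapsto\E\int_Gy(T)z_T\,dx$ is a well-defined linear functional on a subspace of $L^1(D;L^2(\Omega))$, of norm at most $C|z_T|_{L^2(\Omega\times G)}$. By the Hahn--Banach theorem it is represented by some $\tilde u\in L^\infty(D;L^2(\Omega))$ with the same bound.

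Let $u$ be a progressively measurable version of $\E[\tilde u(t,x)\,|\,\cF_t]$. It obeys that bound too, and $\E\int_Dyu=\E\int_Dy\tilde u$ because $y$ is adapted. Now \eqref{dual} shows that $\int_Gy(0)z(0)\,dx=0$ for every $y(0)\in L^2(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $I=(t_1,t_2)\subset(0,T)$ have length $\delta\le1$. Set
$$
Y(t)=\int_{t_1}^ta_3\,dW,\qquad\Omega_I=\Big\{\sup_{t\in I}|Y(t)|_{H^l(G)}\le1\Big\}.
$$
A continuous Hilbert-valued martingale that starts at zero and has quadratic variation at most $v$ leaves the unit ball with probability at most $Ce^{-1/(Cv)}$; see \cite{KS}. Hence $\mathbb P(\Omega_I^c\,|\,\cF_{t_1})\le Ce^{-1/(C\delta)}$. It\^o's formula gives $\E\big[|y(t_2)|^4_{L^2(G)}\,\big|\,\cF_{t_1}\big]\le C|y(t_1)|^4_{L^2(G)}$. By the conditional Cauchy--Schwarz inequality,
\begin{equation}\label{bad}
\E\big[\mathbf 1_{\Omega_I^c}|y(t_2)|^2_{L^2(G)}\big]\le Ce^{-1/(C\delta)}\|y(t_1)\|^2 .
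\end{equation}

The function $v=e^{-Y}y$ vanishes on $\partial G$ and solves, path by path,
$$
\cL v=(a_1+2A\nabla Y)\cdot\nabla v+\Big(a_2-\tfrac12a_3^2+\dv(A\nabla Y)+A\nabla Y\cdot\nabla Y+a_1\cdot\nabla Y\Big)v .
$$
Since $H^l(G)\subset C^2(\bar G)$, these coefficients and $Y$ are bounded on $\Omega_I$ by a deterministic constant. Lemma \ref{interp} covers equations without noise, and its constants are uniform in the observation set. So there is a deterministic $\eta>0$ such that, if $|I\setminus\cT|\le\eta\delta$, then almost surely on $\Omega_I$,
$$
|y(t_2)|_{L^2(G)}\le Ce^{-1/\delta}|y(t_1)|_{L^2(G)}+e^{C/\delta}\int_{\mathbf D(\omega)\cap(I\times G)}|y|\,dxdt .
$$
Together with \eqref{bad}, this gives constants $\vartheta,C_4>0$ such that, for all sufficiently short intervals of this kind,
$$
\|y(t_2)\|\le e^{-\vartheta/\delta}\|y(t_1)\|+e^{C_4/\delta}\delta^{1/2}\Big(\E\int_{\mathbf D(\omega)}y^2\,dxdt\Big)^{1/2}.
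$$
We now sum as in the proof of Theorem \ref{th1}, with $q=C_4/(C_4+\vartheta)$ and $\ell$ small, and use $\sum_j\delta_j^{1/2}<\infty$.
\end{proof}

\section{Further comments}

We close with three questions that the arguments above leave open.

\begin{itemize}
\item {\bf Random sets and rough noise.} Theorem \ref{th1} allows a bounded $a_3$ but needs a deterministic set, while Theorem \ref{th3} allows random sets but needs a smooth $a_3$. A common extension would seem to require a pathwise form of Lemma \ref{order}, valid outside an event of exponentially small probability.

\item {\bf Noise acting on the gradient.} If $g$ contains a first order derivative of $U$, the right-hand side of \eqref{C1} contains $\mu|\nabla U|^2$, which the left-hand side cannot absorb. Our proof does not cover such equations.

\item {\bf Control of forward equations.} Theorem \ref{th2} concerns the backward equation. Controlling a forward equation through its drift alone, as in \cite{Lu,YZ,LW}, requires observing a backward equation without its second component $Z$. We make no claim about that problem, because Lemma \ref{split} has no counterpart that is free of $Z$.
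\end{itemize}

\begin{thebibliography}{99}

\bibitem{AEWZ} J.~Apraiz, L.~Escauriaza, G.~Wang and C.~Zhang, Observability inequalities and measurable sets, \emph{J. Eur. Math. Soc.} 16 (2014), 2433--2475.

\bibitem{BRT} V.~Barbu, A.~R\u{a}\c{s}canu and G.~Tessitore, Carleman estimates and controllability of linear stochastic heat equations, \emph{Appl. Math. Optim.} 47 (2003), 97--120.

\bibitem{BM} N.~Burq and I.~Moyano, Propagation of smallness and control for heat equations, \emph{J. Eur. Math. Soc.} 25 (2023), 1349--1377.

\bibitem{DG} D.~G.~de Figueiredo and J.-P.~Gossez, Strict monotonicity of eigenvalues and unique continuation, \emph{Comm. Partial Differential Equations} 17 (1992), 339--346.

\bibitem{EF} L.~Escauriaza and F.~J.~Fern\'andez, Unique continuation for parabolic operators, \emph{Ark. Mat.} 41 (2003), 35--60.

\bibitem{EFV} L.~Escauriaza, F.~J.~Fern\'andez and S.~Vessella, Doubling properties of caloric functions, \emph{Appl. Anal.} 85 (2006), 205--223.

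\bibitem{EMZ} L.~Escauriaza, S.~Montaner and C.~Zhang, Analyticity of solutions to parabolic evolutions and applications, \emph{SIAM J. Math. Anal.} 49 (2017), 4064--4092.

\bibitem{FI} A.~V.~Fursikov and O.~Yu.~Imanuvilov, \emph{Controllability of Evolution Equations}, Lecture Notes Series 34, Seoul National University, 1996.

\bibitem{GT} M.~Gonz\'alez-Burgos and L.~de Teresa, Controllability results for cascade systems of $m$ coupled parabolic PDEs by one control force, \emph{Port. Math.} 67 (2010), 91--113.

\bibitem{KS} O.~Kallenberg and R.~Sztencel, Some dimension-free features of vector-valued martingales, \emph{Probab. Theory Related Fields} 88 (1991), 215--247.

\bibitem{KT} H.~Koch and D.~Tataru, Carleman estimates and unique continuation for second order parabolic equations with nonsmooth coefficients, \emph{Comm. Partial Differential Equations} 34 (2009), 305--366.

\bibitem{KR} P.~Koskela and S.~Rohde, Hausdorff dimension and mean porosity, \emph{Math. Ann.} 309 (1997), 593--609.

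\bibitem{Liu} X.~Liu, Global Carleman estimate for stochastic parabolic equations, and its application, \emph{ESAIM Control Optim. Calc. Var.} 20 (2014), 823--839.

\bibitem{LW} Y.~Liu and W.~Wu, Null and approximate controllability of stochastic parabolic equations from measurable space--time sets, arXiv:2611.40695.

\bibitem{Log} A.~Logunov, Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure, \emph{Ann. of Math.} 187 (2018), 221--239.

\bibitem{LM} A.~Logunov and E.~Malinnikova, Quantitative propagation of smallness for solutions of elliptic equations, \emph{Proc. Int. Congress of Mathematicians, Rio de Janeiro 2018}, Vol.~III, 2391--2411.

\bibitem{Lu} Q.~L\"u, Some results on the controllability of forward stochastic heat equations with control on the drift, \emph{J. Funct. Anal.} 260 (2011), 832--851.

\bibitem{LWa} Q.~L\"u and Y.~Wang, \emph{Inverse Problems for Stochastic Partial Differential Equations}, arXiv:2411.05534.

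\bibitem{LY} Q.~L\"u and Z.~Yin, Unique continuation for stochastic heat equations, \emph{ESAIM Control Optim. Calc. Var.} 21 (2015), 378--398.

\bibitem{LZ} Q.~L\"u and X.~Zhang, \emph{Mathematical Control Theory for Stochastic Partial Differential Equations}, Springer, Cham, 2021.

\bibitem{Mi} L.~Miller, A direct Lebeau--Robbiano strategy for the observability of heat-like semigroups, \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010), 1465--1485.

\bibitem{PW} K.~D.~Phung and G.~Wang, An observability estimate for parabolic equations from a measurable set in time and its applications, \emph{J. Eur. Math. Soc.} 15 (2013), 681--703.

\bibitem{Si} J.~Simon, Compact sets in the space $L^p(0,T;B)$, \emph{Ann. Mat. Pura Appl.} 146 (1987), 65--96.

\bibitem{TZ} S.~Tang and X.~Zhang, Null controllability for forward and backward stochastic parabolic equations, \emph{SIAM J. Control Optim.} 48 (2009), 2191--2216.

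\bibitem{WZ} M.~Wang and C.~Zhang, Observability from measurable sets for heat equations with bounded space-time potentials, arXiv:2611.16811.

\bibitem{YZ} D.~Yang and J.~Zhong, Observability inequality of backward stochastic heat equations for measurable sets and its applications, \emph{SIAM J. Control Optim.} 54 (2016), 1157--1175.

\end{thebibliography}

\end{document}
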